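\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Gm{{\mathbb G}_m}
\def\sE{\mathcal{E}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\ol{\overline}
\def\wh{\widehat}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

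\title[Characterization of affine spaces]{Characterization of affine spaces via int-amplified endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth complex affine varieties which admit an int-amplified endomorphism. They are exactly the quotients of $\A^a\times\Gm^b$ by finite groups acting linearly on the first factor and freely on the second. In particular, the affine spaces are the only simply connected ones. No assumption is made on direct images of line bundles or on the ramification inside the variety.
\end{abstract}

\maketitle

\section{Introduction}
Fakhruddin \cite{fakhruddin} asked whether a smooth rationally connected projective variety with a polarized endomorphism is toric. Affirmative answers were obtained under additional conditions on the endomorphism $f$. Hwang--Nakayama \cite{hn}, Meng--Zhang \cite{mzhang} and Meng--Zhong \cite{mzhong} treated the case where the ramification divisor is totally invariant (see also \cite{myy}), and Jiang--Luo \cite{jl} treated Galois endomorphisms. Yoshikawa \cite{yoshikawa}, following the results of Thomsen \cite{thomsen} and Achinger \cite{achinger} on the Frobenius morphism, showed that a smooth projective variety with an int-amplified endomorphism $f$ is toric exactly when $f_*L$ splits into line bundles for all line bundles $L$. We solve the affine version of the problem with no condition of this kind.

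We call a finite endomorphism $f$ of a smooth affine variety $X$ \emph{int-amplified} if it extends to a finite endomorphism of a normal completion $\ol X$, some iterate of which is ramified along every component of $\ol X\setminus X$. The completion may have arbitrary normal singularities and need not be projective. Restrictions of int-amplified endomorphisms in the usual sense to totally invariant smooth affine open subsets are examples. So are the polynomial self-maps of $X\subset\C^N$ for which $\|f(x)\|$ is comparable to $\|x\|^q$ at infinity, for an integer $q\ge2$.

\begin{thm}\textup{(Theorem \ref{if part}, Theorem \ref{only if part})}\label{main theorem}
A smooth complex affine variety $X$ admits an int-amplified endomorphism if and only if
\[
X\simeq(\A^a\times\Gm^b)/G
\]
for a finite group $G$ acting linearly on $\A^a$ and freely on $\Gm^b$.
\end{thm}

If $b>0$, then this quotient has infinite fundamental group and Euler characteristic zero. If $b=0$, then $G$ is trivial. This gives a characterization of affine spaces in every dimension.

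\begin{cor}\label{affine space}
For a smooth complex affine variety $X$ of dimension $n$, the following are equivalent.
\begin{enumerate}
\item $X\simeq\A^n$.
\item $X$ admits an int-amplified endomorphism and $\pi_1(X)$ is finite.
\item $X$ admits an int-amplified endomorphism and its topological Euler characteristic is nonzero.
\end{enumerate}
\end{cor}

Topology alone does not characterize $\A^n$: the Ramanujam surface \cite{ramanujam} and the Russell cubic \cite{ml} are contractible. By Corollary \ref{affine space}, no such exotic space has an int-amplified endomorphism. There is also a version in which $X$ is not assumed to be algebraic.

\begin{cor}\label{stein}
Let $X\subset\C^N$ be a closed connected complex submanifold of dimension $n$. Let $f\colon X\to X$ be a holomorphic map such that
\begin{equation}\label{growth}
C^{-1}(1+\|x\|)^q\le 1+\|f(x)\|\le C(1+\|x\|)^q\qquad(x\in X)
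\end{equation}
for a constant $C$ and an integer $q\ge2$. If $\deg f\ge q^n$, then a finite unramified cover of $X$ is biholomorphic to $\C^a\times(\C^*)^b$. If $X$ is moreover simply connected, then it is biholomorphic to $\C^n$.
\end{cor}

\begin{rmk}
Ramification along all the components at infinity is needed, since $Y\times\A^1$ has a non-invertible finite endomorphism for every $Y$. Theorem \ref{main theorem} says nothing about endomorphisms which extend to no completion. Our argument does not settle Fakhruddin's question itself, because it relies on the totally invariant divisors at infinity.
\end{rmk}

The proof of the ``only if'' part goes as follows. Pushing forward the ramification divisors, we show that $\ol X$ is isomorphic in codimension one to a variety of Fano type. After a finite cover, its Cox ring $R$ is factorial and klt, and the equations $t_1,\dots,t_r$ of the boundary components satisfy $\phi(t_i)=t_i^{q_i}$ for the induced endomorphism $\phi$. The main step is Theorem \ref{splitting}, which states that $R=R'[t_1,\dots,t_r]$. The smoothness of $X$ then forces $R'$ to be a polynomial ring.

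To split off $t_1$, we use the trace of $\phi$ to find a totally invariant prime $\p$ at which $\phi$ is ramified only along $t_1=0$. Since the local fundamental group at $\p$ is finite, the iterates of $\phi$ become Galois there, and their inertia groups define a formal Euler derivation. The trace turns it into a grading of the whole ring $R$. The leading part of $\phi$ for this grading gives a second Galois tower, now a global one, and its inertia groups provide the splitting.

Three ideas come from earlier work. The passage to the Cox ring follows \cite{achinger} and \cite{yoshikawa}. The normalized push-forward of ramification divisors, with the formula for its log discrepancies, is taken from \cite{yoshikawa-cy}. The prime $\p$ is modeled on the splitting prime of Aberbach--Enescu \cite{ae}; the trace of an endomorphism also replaces the Cartier operator in \cite{kt}.

All varieties and rings are over $\C$. For singularities of pairs we use the terminology of \cite{km}.

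\section{Endomorphisms on Cox rings of completions}
In this section, we attach to an int-amplified endomorphism of an affine variety an endomorphism of a factorial klt ring.

\begin{defn}\label{definition}
Let $X$ be a smooth affine variety. A finite endomorphism $f$ of $X$ is \emph{int-amplified} if it extends to a finite endomorphism $\ol f$ of a normal complete variety $\ol X$ containing $X$ as an open subset, and some iterate of $\ol f$ is ramified along every prime divisor in $\ol X\setminus X$.
\end{defn}

We denote these prime divisors by $D_1,\dots,D_r$. Their union is $\ol X\setminus X$, because $X$ is affine. Since $f$ is finite, we have $\ol f^{-1}(X)=X$, so $\ol f$ permutes the $D_i$. After replacing $f$ by an iterate, we may assume
\begin{equation}\label{invariant}
\ol f^*D_i=q_iD_i,\qquad q_i\ge2\qquad(i=1,\dots,r).
\end{equation}

\begin{lem}\label{examples}
An endomorphism $f$ of a smooth affine variety $X$ is int-amplified in each of the following cases.
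\begin{enumerate}
\item $f$ extends to a finite endomorphism $\ol f$ of a normal projective completion $\ol X$, with $\ol f^{-1}(X)=X$ and with $\ol f^*L-L$ ample for some ample divisor $L$.
\item $f$ satisfies \eqref{growth} for a closed embedding $X\subset\A^N$ and an integer $q\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $\ol f^*D_i=q_iD_i$ with $q_i\ge1$. Put $n=\dim X$ and $d=\deg f$, and take a rational number $\lambda>1$ such that $\ol f^*L-\lambda L$ is ample. Then $d^{-e}(\ol f^e_*L)\cdot L^{n-1}\le\lambda^{-e}L^n$. For large $m$, the divisor $mL-D_i$ is linearly equivalent to an effective one. Since $d^{-e}\ol f^e_*D_i=q_i^{-e}D_i$, we obtain $q_i\ge\lambda>1$.

(2) Let $\ol X$ be the normalization of the closure of $X$ in $\P^N$, and let $H=\divi(x_0)$ be the divisor at infinity. By \eqref{growth}, the rational sections $x_0^q,x_0^qf_1,\dots,x_0^qf_N$ of $\mathcal O(qH)$ are locally bounded, hence regular, and they have no common zero. Thus $f$ extends to an endomorphism with $\ol f^*H=qH$, which is finite because $H$ is ample.
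\end{proof}

\begin{lem}\label{fano type}
In Definition \ref{definition}, $\ol X$ is isomorphic in codimension one to a $\Q$-factorial projective variety of Fano type.
\end{lem}

\begin{proof}
We assume \eqref{invariant} and put $d=\deg f$. Since $X$ is affine, there is a rational section $\theta$ of $\omega_X^{\otimes2}$ such that $-\divi_X\theta$ is a smooth effective divisor or zero. Embed $X$ in $\A^N$. Take a smooth projective completion $W$ of $X$ which maps to both $\ol X$ and $\P^N$, such that the union of $W\setminus X$ and the support of $\divi_W\theta$ has simple normal crossings. The pullback $H$ of the hyperplane at infinity is base point free and has support $W\setminus X$. For large $c$ and a general effective $\Q$-divisor $\Theta\sim_\Q cH$, put
\[
\Delta_W=-\tfrac12\divi_W\theta-cH+\Theta.
\]
Then $(W,\Delta_W)$ is sub-klt, $K_W+\Delta_W\sim_\Q0$, and $\Delta_W$ is effective on $X$. Its push-forward $\Delta_0$ to $\ol X$ has the same three properties.

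Put
\[
\Delta_e=d^{-e}\,\ol f^e_*\bigl(\Delta_0+\Ram(\ol f^e)\bigr).
\]
The ramification formula gives $K_{\ol X}+\Delta_e\sim_\Q0$. Let $E$ be a prime divisor on a normal model over $\ol X$. Let $E_j$ be the divisors above $E$ on the normalized base change by $\ol f^e$, with ramification indices $r_j$ and residue degrees $d_j$. The formula defining $\Delta_e$ also relates the crepant pullbacks of $\Delta_0$ and $\Delta_e$ on these models. Since $\sum r_jd_j=d^e$, the log discrepancies satisfy
\[
a(E;\ol X,\Delta_e)=d^{-e}\sum_jd_j\,a(E_j;\ol X,\Delta_0)>0.
\]
In particular, $a(D_i;\ol X,\Delta_e)=q_i^{-e}a(D_i;\ol X,\Delta_0)$. Hence, for large $e$, the divisor $\Delta_e$ is effective and contains every $D_i$, and $(\ol X,\Delta_e)$ is klt.

Take a log resolution $W'$ of this pair which is projective and dominates $W$. We can write $K_{W'}+B\sim_\Q E'$, where $(W',B)$ is klt, $B$ contains the strict transforms of the $D_i$ and all divisors exceptional over $\ol X$, and $E'$ is an effective divisor whose components are exactly these exceptional divisors. The divisor $B$ is big, since its support contains that of the pullback of $H$. By \cite{bchm}, the pair $(W',B)$ has a good minimal model. As $\kappa(E')=0$, the map to this model contracts exactly the components of $E'$. The model is therefore isomorphic to $\ol X$ in codimension one. It carries a klt Calabi--Yau pair with big boundary, so it is of Fano type.
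\end{proof}

A finite extension of normal domains, or a finite surjective morphism of normal varieties, is \emph{quasi-\'etale} if it is unramified in codimension one. We say that a normal domain or variety is \emph{simply connected in codimension one} if all its quasi-\'etale covers are trivial. We use the following theorem of Braun, which extends \cite{xu}.

\begin{thm}[\cite{braun}]\label{finiteness}
The smooth locus of a projective variety of Fano type has finite fundamental group. The same holds for the smooth locus of a small conical neighborhood of a point of a klt variety.
\end{thm}

The rings which we obtain have the following properties.

\begin{setting}\label{setting}
$R=\bigoplus_{v\in\Lambda}R_v$ is a finitely generated $\C$-algebra graded by a lattice $\Lambda$. A homomorphism $\deg\colon\Lambda\to\Z$ makes it nonnegatively graded with degree zero part $\C$. We write $\m$ for the ideal of elements of positive degree and $T=\mathrm{Hom}(\Lambda,\C^*)$. We assume the following.
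\begin{enumerate}
\item $R$ is factorial, klt, and simply connected in codimension one.
\item $\phi\colon R\to R$ is a finite injective homomorphism with $\phi(R_v)\subset R_{Fv}$, where $F\colon\Lambda\to\Lambda$ is injective and $\lim_{e\to\infty}\deg(F^{-e}v)=0$ for every $v\in\Lambda$.
\item $t_1,\dots,t_r$ are pairwise non-associate homogeneous prime elements, and $\phi(t_i)=t_i^{q_i}$ with $q_i\ge2$.
\end{enumerate}
\end{setting}

\begin{prop}\label{cox ring}
In Definition \ref{definition}, assume \eqref{invariant} and assume that $\ol X$ is simply connected in codimension one. Then $R=\Cox(\ol X)$, the endomorphism induced by $\ol f$, and suitable equations $t_i$ of the $D_i$ satisfy Setting \ref{setting}. Moreover, $\Spec R[(t_1\cdots t_r)^{-1}]$ is a $T$-torsor over $X$.
\end{prop}

\begin{proof}
The class group and the Cox ring depend only on $\ol X$ in codimension one. By Lemma \ref{fano type}, $\Lambda=\Cl(\ol X)$ is finitely generated. It is torsion free, as a torsion class gives a quasi-\'etale cover. The ring $R$ is finitely generated by \cite{bchm}, factorial by \cite{ekw}, and klt by \cite[Theorem 1.1]{gost}. We let $\deg$ be the degree with respect to an ample divisor on the projective model.

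Outside codimension two, $\Spec R$ is a $T$-torsor over the smooth locus of $\ol X$. The latter is simply connected by Theorem \ref{finiteness} and the assumption, so every quasi-\'etale cover of $R$ is abelian. Since $R$ is factorial and its units are constants, Kummer theory shows that such a cover is trivial.

Let $F=\ol f^*$ be the pullback of Weil divisor classes. As in \cite[Section 2]{yoshikawa}, pulling back sections gives an injective homomorphism $\phi$ with $\divi\phi(s)=\ol f^*\divi(s)$ for homogeneous $s$. Rescaling the $t_i$ gives (3). Every section of $\ol f^*L$ satisfies its characteristic polynomial, whose coefficients are sections of multiples of $L$. Since $F$ has finite cokernel, $\phi$ is finite. The map $F^{-1}=\ol f_*/\deg f$ preserves effectivity and sends $[D_i]$ to $q_i^{-1}[D_i]$. For every $v$, both classes $m\sum[D_i]\pm v$ are effective for large $m$, because $X$ is affine. This proves (2). The last assertion follows from $R[(t_1\cdots t_r)^{-1}]=\bigoplus_{L\in\Lambda}H^0(X,L)$.
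\end{proof}

\section{Proof of the ``if'' part}
In this section, we construct endomorphisms on the varieties in Theorem \ref{main theorem}.

\begin{thm}\label{if part}
Let a finite group $G$ act linearly on $\A^a$ and freely on $\Gm^b$. Then $(\A^a\times\Gm^b)/G$ admits an int-amplified endomorphism.
\end{thm}

\begin{proof}
Let $m\ge3$ be a multiple of $|G|$, and put $q=(m-1)^2$. The invariant forms of degree $m$ on $\A^a$ have no common zero except the origin, as we see by multiplying the translates of a linear form. By Bertini's theorem, the differential of a general such form vanishes only at the origin. It is an equivariant map from $\A^a$ to the dual space. Composing it with a similar map in the opposite direction, we obtain a finite equivariant self-map of $\A^a$ which is homogeneous of degree $q$. It extends to $\P^a$.

Each $g\in G$ acts on $S=\Gm^b$ as a group automorphism followed by the translation by an element $c_g$. The class of the cocycle $(c_g)$ in $H^1(G,S)$ is killed by $|G|$, and $S$ is divisible. After changing the origin, we may therefore assume $c_g^{|G|}=1$. Then the $q$-th power map of $S$ commutes with $G$. It extends to a complete toric variety $\ol S$ given by a $G$-invariant fan. The product of the two maps descends to $(\P^a\times\ol S)/G$, and its pullback multiplies every boundary divisor by $q$.
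\end{proof}

\section{Euler derivations at totally invariant primes}
In this section, we work in Setting \ref{setting} with $r\ge1$, and construct a new grading of $R$. We put $t=t_1$ and $q=q_1$, and we replace $\phi$ by an iterate when needed. A prime $\p$ is \emph{totally invariant} if it is the only prime whose preimage under $\phi$ is $\p$.

Let $d$ be the degree of $\phi$. Let $\Tr$ be the trace from the fraction field of $R$ to its image under $\phi$, followed by $\phi^{-1}$. It sends $R_v$ to $R_{F^{-1}v}$, which is understood to be zero if $F^{-1}v\notin\Lambda$. By Newton's identities, every $x\in R$ satisfies
\begin{equation}\label{newton}
x^d+\phi(c_1)x^{d-1}+\dots+\phi(c_d)=0,
\end{equation}
where $c_k$ is a $\Q$-linear combination of the products $\prod_j\Tr(x^{k_j})$ with $k_j\ge1$ and $\sum k_j=k$.

Since $R$ is factorial, there is a rational top form $\omega$ with divisor $-\divi(t)$. Write $\phi^*\omega=J\omega$. The divisor of $J$ is $\Ram(\phi)-(q-1)\divi(t)$. Thus $J$ is a homogeneous element of $R$ which is divisible by $t_2,\dots,t_r$ and not by $t$. As $J^{-1}$ lies in the inverse different, we obtain a map
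\[
\tau\colon R\to R,\qquad\tau(y)=\Tr(y/J),
\]
satisfying $\tau(\phi(x)y)=x\tau(y)$. The corresponding objects for $\phi^e$ are $J_e=J\phi(J)\cdots\phi^{e-1}(J)$ and $\tau^e$. An ideal $I$ is called \emph{compatible} if $\tau(I)\subset I$.

\begin{lem}\label{splitting prime}
After replacing $\phi$ by an iterate, there is a totally invariant homogeneous prime $\p$ such that $t\in\p$, $J\notin\p$, and $\p$ contains every proper homogeneous compatible ideal.
\end{lem}

\begin{proof}
Let $\fb\subset\m$ be the sum of all proper homogeneous compatible ideals. It is compatible, and it can only grow when $\phi$ is replaced by an iterate. Since $R$ is Noetherian, we may assume that it no longer grows. The ideal $(t)$ is compatible, because it is totally invariant and does not contain $J$. Hence $t\in\fb$.

If $x\in\fb$, then $\Tr(x^k)=\tau(Jx^k)\in\fb$ for all $k\ge1$, so $x^d\in\phi(\fb)R$ by \eqref{newton}. Write $\Phi$ for the self-map of $\Spec R$ and $Z$ for the zero set of $\fb$. We have shown that $\Phi^{-1}(Z)\subset Z$. The sequence $\Phi^{-e}(Z)$ stabilizes and $\Phi$ is surjective, so $\Phi^{-1}(Z)=Z$. Thus $\Phi$ permutes the components of $Z$. After a further iteration, all minimal primes of $\fb$ are totally invariant by the going-down theorem.

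If they all contained $J$, then they would contain every $\phi^i(J)$, and $J_e$ would lie in $\fb$ for large $e$. This contradicts $\tau^e(J_e)=d^e$. We take as $\p$ a minimal prime of $\fb$ which does not contain $J$.
\end{proof}

The next lemma will be used twice, first locally and then globally.

\begin{lem}\label{galois}
Let $S_0\subset S$ be a finite extension of normal Noetherian domains over $\C$, with $S$ simply connected in codimension one. Assume that every ramified height one prime $E$ of $S$ is the only prime over $E\cap S_0$. Then the extension is Galois. If $E$ has ramification index $m>1$, then its inertia group is central, and it is identified with $\mu_m$ in such a way that $\zeta\in\mu_m$ multiplies every eigenvector $x$ by $\zeta^{\ord_E(x)}$.
\end{lem}

\begin{proof}
All primes of $S$ over a given height one prime of $S_0$ have the same ramification index. By Abhyankar's lemma, the Galois closure is quasi-\'etale over $S$, so it equals $S$. The action on the conormal line identifies the inertia group of $E$ with $\mu_m$. The whole Galois group preserves $E$ and fixes the roots of unity, so it centralizes this subgroup.
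\end{proof}

\begin{prop}\label{local}
Let $\p$ be as in Lemma \ref{splitting prime}. There is a valuation $w\colon R_\p\setminus\{0\}\to\Z_{\ge0}$ with the following properties, where $\fa_m=\{x\in R\mid w(x)\ge m\}$.
\begin{enumerate}
\item The ideals $\fa_m$ are homogeneous, and $\fa_1=\p$.
\item $w(\phi(x))=qw(x)$ and $w(\Tr x)\ge w(x)/q$ for all $x\in R_\p$.
\item There are a derivation $\partial$ of $R$ and an element $h\in R\setminus\p$ such that
\begin{equation}\label{euler}
\partial t_i\in t_iR\quad\text{and}\quad\partial x-mhx\in\fa_{m+1}\qquad(1\le i\le r,\ m\ge0,\ x\in\fa_m).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the local Galois tower.}
Let $A$ be a strict henselization of $R_\p$. Lift a transcendence basis of the residue field of $\p$ to elements $z_1,\dots,z_s$ of $R$. Then $A$ is the henselization of a klt variety over $\ol{\C(z_1,\dots,z_s)}\simeq\C$ at a closed point. By Theorem \ref{finiteness}, $A$ has a finite quasi-\'etale Galois extension $B$ which is simply connected in codimension one. We denote its Galois group by $\Gamma$. The ring $B$ is an excellent normal local domain. We write $\n$ for the maximal ideal of its completion $\wh B$.

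Since $\p$ is totally invariant, $\phi$ is a finite local endomorphism of $R_\p$. It extends to a finite endomorphism of $A$, and then to a finite endomorphism $\phi'$ of $B$, because $B$ is simply connected in codimension one. We fix such an extension for the moment.

Let $\sE$ be the set of height one primes of $B$ containing $t$. The element $t$ is a uniformizer at each of them. The self-map of the finite set $\sE$ induced by $\phi'$ is surjective, hence bijective. As $J_e$ is a unit in $B$, the map $\phi'^e$ has ramification index $q^e$ at the primes in $\sE$ and is unramified at all other height one primes. By Lemma \ref{galois}, $B$ is Galois over $\phi'^e(B)$. Its group $G_e$ is generated by the inertia groups, since $\phi'^e(B)\simeq B$ is simply connected in codimension one. Hence $G_e$ is a quotient of $(\mu_{q^e})^{\sE}$. The resulting actions of these groups on $B$ are compatible as $e$ grows.

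\emph{Step 2: the valuation.}
The inertia group of $E\in\sE$ acts trivially on $\wh B/E\wh B$. The formula for eigenvectors in Lemma \ref{galois} therefore remains true on $\wh B$, with the order taken along any component of $E\wh B$. Fix $k$. By Chevalley's lemma, there is $N$ such that every element of order at least $N$ along one of these components lies in $\n^k$. Eigenvectors in $\wh B/\n^k$ lift to eigenvectors in $\wh B$. Thus every character of $(\mu_{q^e})^\sE$ occurring in $\wh B/\n^k$ is given by a vector in $\{0,\dots,N-1\}^\sE$, and the eigenspace decomposition is independent of $e$ once $q^e\ge N$.

Letting $k$ grow, we can write every $x\in\wh B$ uniquely as a convergent sum
\[
x=\sum_{a\in\Z_{\ge0}^\sE}x_a,
\]
where $x_a$ has character $a$ for all $e$. If $x_a\ne0$, then $\ord_E(x_a)=a_E$ for all $E$. Put $|a|=\sum a_E$ and $w(x)=\min\{|a|\mid x_a\ne0\}$. Since $\wh B$ is a domain, $w$ is a valuation. Its ideals $\fa'_m=\{w\ge m\}\subset\wh B$ are
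\begin{equation}\label{intrinsic}
\fa'_m=\sum_{|a|=m}B\Bigl(-\sum_Ea_EE\Bigr)\wh B.
\end{equation}
Indeed, each ideal on the right is closed and stable under all $G_e$, so it contains $x$ exactly when it contains all the components of $x$.

By \eqref{intrinsic}, $w$ does not depend on the choice of $\phi'$, and it is invariant under every automorphism of $B$ preserving $tB$. The elements of $T$ extend to such automorphisms, so the ideals $\fa_m$ are homogeneous.

The abelian group $G_{e+1}$ preserves $\phi'(B)$ and acts on it through $\phi'G_e\phi'^{-1}$. Hence $\phi'$ sends eigenvectors to eigenvectors. Comparing the orders along $\sE$, we see that it permutes the entries of the character and multiplies them by $q$. Thus $w(\phi'(x))=qw(x)$. Moreover, $\phi'(\wh B)=\wh B^{G_1}$ contains the elements of character zero, so $\phi'$ induces an automorphism of $\wh B/\fa'_1$.

After the base change to $A$, the finite $R_\p$-algebra $\phi_*R_\p$ becomes a product of copies of $A$, each with an extension of $\phi$ as its structure map. Consequently, for $x\in R_\p$, the element $\Tr x$ is a $\Q$-linear combination of elements
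\[
\gamma\,\phi'^{-1}\Bigl(\sum_{g\in G_1}gx\Bigr),
\]
where $\gamma\in\Gamma$, and $\phi'$, with its group $G_1$, runs over finitely many choices. This proves (2). If we put $\nu(x)=\sup\{k\mid x\in\n^k+\fa'_1\}$, the same expression gives
\begin{equation}\label{order}
\nu(\Tr x)\ge\nu(x).
\end{equation}

\emph{Step 3: the center of $w$ is $\p$.}
Suppose that $\fa_1\ne\p$. The local domain $B/(\fa'_1\cap B)$ then has positive dimension, and it is algebraic over $R/\fa_1$. A Rees valuation of its maximal ideal bounds $\nu$ from above, and restricts to a divisorial valuation of $R/\fa_1$. A divisorial valuation grows at most linearly with the degree. Hence there is a constant $C$ such that $\nu(y)\le C\deg y$ for all homogeneous $y\in R\setminus\fa_1$.

Take $x\in(\p\cap R_v)\setminus\fa_1$, and choose $e$ with $C\deg(F^{-e}v)<1$. For $k\ge1$, the element $\Tr^e(x^k)$ lies in $R_{kF^{-e}v}$, and it has $\nu\ge k$ by \eqref{order}. So it belongs to $\fa_1$. Equation \eqref{newton} for $\phi^e$ now gives $x^{d^e}\in\phi^e(\fa_1)R\subset\fa_1$, which is a contradiction. This proves (1), and it shows that the prime $\fa'_1$ equals $\n$.

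\emph{Step 4: the derivation.}
Choose finitely many eigenvectors generating $\n$. Then $\fa'_m$ is generated by the monomials in them of value at least $m$, so $\bigoplus_m\fa'_m$ is a finitely generated $\wh B$-algebra. The ideal $\fa'_m\cap\wh A$ contains a power of the maximal ideal. It is stable under the Galois group of $A$ over the henselization of $R_\p$, because the elements of this group extend to $B$. By Galois descent, it equals $\fa_m\wh A$. Taking $\Gamma$-invariants and using faithful flatness, we find that $\bigoplus_m\fa_mR_\p$ is a finitely generated $R_\p$-algebra.

Consider the derivation $x\mapsto\sum_a|a|x_a$ of $\wh B$, and average its conjugates under $\Gamma$. We obtain a derivation $\theta$ of $\wh A$ with $\theta t\in t\wh A$ and $(\theta-m)(\fa_m\wh A)\subset\fa_{m+1}\wh A$ for all $m$. The elements $t_2,\dots,t_r$ are units in $R_\p$, since they divide $J$. Thus $\theta|_R$ is a solution of \eqref{euler} over $\wh A$ with $h=1$.

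By the Leibniz rule, the second condition in \eqref{euler} needs to be checked only on generators of $R$ with $m=0$ and on generators of $\bigoplus_m\fa_mR_\p$. So \eqref{euler} with $h=1$ is a finite system of linear conditions on $\partial$. By faithful flatness it has a solution over $R_\p$. Multiplying this solution by a suitable element of $R\setminus\p$, we obtain (3).
\end{proof}

The trace allows us to take $h=1$ on the whole of $\Spec R$.

\begin{prop}\label{grading}
There is a grading $R=\bigoplus_{m\ge0}R^{(m)}$, compatible with the $\Lambda$-grading, such that $\fa_m=\bigoplus_{j\ge m}R^{(j)}$. For this grading, $t$ is homogeneous of positive weight and $t_2,\dots,t_r$ belong to $R^{(0)}$.
\end{prop}

\begin{proof}
The pairs $(\partial,h)$ of a derivation and an element of $R$ satisfying \eqref{euler} form a $\Lambda$-graded $R$-module. Their second entries form a homogeneous ideal $I$, which is not contained in $\p$ by Proposition \ref{local}(3).

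We claim that $I$ is compatible. Given a pair $(\partial,h)$, put
\[
\partial'x=\tau\bigl(\partial(\phi(x))\bigr).
\]
This is a derivation of $R$, and $\partial't_i=q_it_i\,\tau(\partial t_i/t_i)\in t_iR$. If $x\in\fa_m$, then
\[
\partial(\phi(x))-qmh\,\phi(x)\in\fa_{qm+1}.
\]
Since $J\notin\p$, Proposition \ref{local}(2) gives $\tau(\fa_{qm+1})\subset\fa_{m+1}$. Hence $\partial'x-mq\tau(h)x\in\fa_{m+1}$. So $(\partial',q\tau(h))$ satisfies \eqref{euler}, which proves the claim.

By Lemma \ref{splitting prime}, we have $I=R$. Taking the component of degree $0\in\Lambda$, we obtain a pair $(\partial,1)$ in which $\partial$ preserves each finite-dimensional space $R_v$. The filtration $\fa_m\cap R_v$ is finite, and $\partial$ acts on its $m$-th graded piece as multiplication by $m$. So $\partial$ is diagonalizable, and its eigenspaces give the grading. Each $t_i$ is an eigenvector, because $\partial t_i/t_i$ has degree zero. Finally, $t\in\p$ and $t_i\notin\p$ for $i\ge2$.
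\end{proof}

\section{Proof of the ``only if'' part}
In this section, we split off the equations of the boundary from the Cox ring, and deduce Theorem \ref{main theorem} and Corollary \ref{stein}.

\begin{thm}\label{splitting}
In Setting \ref{setting}, there is a $\Lambda$-graded subalgebra $R'$ such that $R$ is the polynomial ring $R'[t_1,\dots,t_r]$.
\end{thm}

\begin{proof}
It is enough to find a graded subalgebra $R_1$ containing $t_2,\dots,t_r$ such that $R$ is the polynomial ring $R_1[t_1]$. Indeed, $R_1\simeq R/t_1R$ then satisfies Setting \ref{setting} with the induced endomorphism, and we conclude by induction on $r$. We use the notation of Section 4, and refer to the grading of Proposition \ref{grading} as the weight.

\emph{Step 1: the leading part of $\phi$.}
For $x\in R^{(m)}$, let $\psi(x)$ be the component of $\phi(x)$ of weight $qm$. By Proposition \ref{local}(2), this defines an injective homomorphism $\psi\colon R\to R$. It satisfies $\psi(R_v)\subset R_{Fv}$ and $\psi(t)=t^q$. For $x\in R^{(m)}$, the coefficients in \eqref{newton} satisfy $w(\phi(c_k))\ge km$. The component of weight $dm$ of that equation shows that $x$ is integral over $\psi(R)$. Hence $\psi$ is finite.

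For $s\in\C^*$, let $\lambda_s$ be the automorphism of $R$ which multiplies $R^{(m)}$ by $s^m$. It preserves the divisor of $\omega$, so it multiplies $\omega$ by $s^\alpha$ for some integer $\alpha$. The homomorphisms $\phi_s=\lambda_s\circ\phi\circ\lambda_s^{-q}$ tend to $\psi$ as $s\to0$, and
\[
\phi_s^*\omega=s^{(1-q)\alpha}\lambda_s(J)\,\omega.
\]
At a general point, the left side tends to $\psi^*\omega\ne0$. Also, $\lambda_s(J)$ tends to the weight zero component $J_0$ of $J$, which is nonzero because $J\notin\p$. Therefore $\alpha=0$ and $\psi^*\omega=J_0\omega$. It follows that, apart from $t$, every prime element at which $\psi^e$ is ramified divides $J_0\psi(J_0)\cdots\psi^{e-1}(J_0)$. This is a nonzero element of $R^{(0)}$, so all its factors belong to $R^{(0)}$.

\emph{Step 2: the global Galois tower.}
Let $S_e\subset R$ be the normalization of the subalgebra generated by $\psi^e(R)$ and $R^{(0)}$. Then $S_{e+1}\subset S_e$, and $R$ is finite over $S_e$. This extension is unramified at every prime element lying in $R^{(0)}$, since that element is a uniformizer belonging to $S_e$. By Step 1, it is unramified at all height one primes other than $(t)$. The prime $(t)$ is the only one over its image, as $t^{q^e}\in S_e$.

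The valuation $\ord_t$ is trivial on $R^{(0)}$, which is finite over $\psi^e(R^{(0)})$. So for this valuation the extension $\psi^e(R)\subset S_e$ is an extension of constants, and it is unramified. Hence the ramification index of $S_e\subset R$ at $(t)$ is $q^e$.

By Lemma \ref{galois}, $R$ is Galois over $S_e$, and the inertia groups of $(t)$ give an action of $\mu=\bigcup_e\mu_{q^e}$ on $R$. The torus $T$ preserves $S_e$, so it normalizes the finite Galois group. Being connected, it centralizes this group. Thus $\mu$ preserves each $R_v$, and $R$ is spanned by eigenvectors. An eigenvector $x$ has character $\zeta\mapsto\zeta^{\ord_t(x)}$, and $t$ is an eigenvector. So $x/t^{\ord_t(x)}$ is invariant. Since the characters $\zeta\mapsto\zeta^j$ of $\mu$ are distinct, we obtain
\[
R=\bigoplus_{j\ge0}R^\mu\,t^j.
\]
The ring $R_1=R^\mu$ contains $R^{(0)}$, and hence $t_2,\dots,t_r$.
\end{proof}

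\begin{thm}\label{only if part}
Let $X$ be a smooth affine variety admitting an int-amplified endomorphism. Then $X\simeq(\A^a\times\Gm^b)/G$ for a finite group $G$ acting linearly on $\A^a$ and freely on $\Gm^b$.
\end{thm}

\begin{proof}
By Lemma \ref{fano type} and Theorem \ref{finiteness}, there is a quasi-\'etale Galois cover $\ol X'\to\ol X$ such that $\ol X'$ is simply connected in codimension one. The preimage $X'$ of $X$ is affine, and it is \'etale over $X$ by the purity of the branch locus. The endomorphism $\ol f$ lifts to $\ol X'$, and the lift makes $X'$ satisfy Definition \ref{definition}. We apply Proposition \ref{cox ring} to an iterate of this lift, and put $R=\Cox(\ol X')$.

By Theorem \ref{splitting}, we have $R=R'[t_1,\dots,t_r]$. The variety
\[
Y=\Spec R[(t_1\cdots t_r)^{-1}]=\Spec R'\times\Gm^r
\]
is a $T$-torsor over $X'$, so it is smooth. Hence $R'$ is regular. Therefore $R$ is a regular positively graded ring, that is, a polynomial ring, and the $t_i$ are linearly independent in $\m/\m^2$.

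Every deck transformation lifts to an automorphism of $R$, uniquely up to $T$. These lifts form an algebraic group $\widetilde G$ with identity component $T$, and $Y\to X$ is a $\widetilde G$-torsor. The group $\widetilde G$ is linearly reductive and permutes the lines $\C t_i$. Choose a $\widetilde G$-stable complement of $\m^2+\sum\C t_i$ in $\m$. It gives an equivariant isomorphism
\[
Y\simeq\A^a\times\Gm^r.
\]
Here $\widetilde G$ acts linearly on $\A^a$, and by permuting and rescaling coordinates on $\Gm^r$. The latter action is free, because $\{0\}\times\Gm^r$ is a stable subset of $Y$. In particular, $T$ acts as a subtorus of $\Gm^r$.

By Maschke's theorem, there is a subtorus $S\subset\Gm^r$, stable under the permutations which occur, such that $S\times T\to\Gm^r$ is an isogeny. Then $\widetilde G$ acts transitively on $\Gm^r/S$, and the stabilizer $G$ of the coset $S$ is finite. We conclude that $X=Y/\widetilde G\simeq(\A^a\times S)/G$.
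\end{proof}

\begin{proof}[Proof of Corollary \ref{stein}]
By \eqref{growth}, $f$ is proper, hence finite. Put $\rho=\frac12\log(1+\|x\|^2)$. Since $\rho\circ f-q\rho$ is bounded, the functions $q^{-e}\rho\circ f^e$ converge uniformly to a continuous plurisubharmonic function $u$ such that $u-\rho$ is bounded and $u\circ f=qu$. The masses $M(s)=\int_{\{u<s\}}(dd^cu)^n$ are finite, and they satisfy
\[
(\deg f)\,M(qs)=q^nM(s).
\]
As $\deg f\ge q^n$, they are bounded. By the comparison theorem for Monge--Amp\`ere masses \cite{demailly}, we have $\int_X(dd^c\rho)^n\le\int_X(dd^cu)^n<\infty$. Thus $X$ has finite Fubini--Study volume, and it is algebraic by Stoll's theorem \cite{stoll}. The components of $f$ have polynomial growth, so they are regular functions. The assertion follows from Lemma \ref{examples}(2) and Theorem \ref{only if part}.
\end{proof}

\end{document}
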